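\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\abs}[1]{\vert #1 \vert}
\newcommand{\HH}{\mathcal H}
\newcommand{\XX}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbf P}
\newcommand{\ba}{\mathbf a}
\newcommand{\be}{\mathbf e}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Uniqueness for energy-critical M-K-G]{Uniqueness of finite-energy weak solutions of the Maxwell-Klein-Gordon system in $1+4$ dimensions}
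\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The massless Maxwell-Klein-Gordon system on $\R^{1+4}$ is energy critical. By work of Oh and Tataru, and of Krieger and L\"uhrmann, it is globally well-posed for finite-energy data within the class of strong limits of smooth solutions. We prove that there are no other solutions: every distributional solution with locally bounded energy is gauge equivalent to one of these. No smallness, continuity in time, energy inequality or space-time integrability is assumed. In particular, weak solutions conserve energy, and the Cauchy problem in Lorenz gauge has a unique global finite-energy solution. The proof tests the weak solution against solutions of the linearized system in Lorenz gauge, where they are supported in a cone, and uses the null structure of that gauge to bound them at the energy level.
\end{abstract}

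\maketitle

\section{Introduction}

We work on Minkowski space $\R^{1+4}$, with coordinates $t=x^0$ and $x=(x^1,\dots,x^4)$ and metric $\operatorname{diag}(-1,1,1,1,1)$. Greek indices range over $0,\dots,4$ and roman ones over $1,\dots,4$, with the summation convention. We write $\nabla$ for the spatial gradient, $\partial=(\partial_t,\nabla)$, and $\square=\partial^\mu\partial_\mu$.

The unknowns of the massless Maxwell-Klein-Gordon system (M-K-G) are a real potential $A=(A_0,\mathbf A)$ and a complex scalar field $\phi$. Put
$$
  F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu,\qquad
  D_\mu=\partial_\mu-iA_\mu,\qquad
  \square_A=D^\mu D_\mu .
$$
The system is
\begin{equation}\label{MKG}
  \partial^\nu F_{\nu\mu}=J_\mu\equiv\im\bigl(\phi\,\overline{D_\mu\phi}\bigr),
  \qquad
  \square_A\phi=0 .
\end{equation}
Smooth solutions conserve the energy
$$
  \mathcal E=\frac12\int_{\R^4}\Bigl(\sum_{\mu<\nu}\abs{F_{\mu\nu}}^2+\sum_\mu\abs{D_\mu\phi}^2\Bigr)dx .
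$$
In four space dimensions $\mathcal E$ is invariant under the scaling $(A,\phi)\to\lambda(A,\phi)(\lambda t,\lambda x)$ of \eqref{MKG}, so the problem is energy critical. The system is also invariant under the gauge transformations
\begin{equation}\label{gauge}
  A\to A+\partial\chi,\qquad \phi\to e^{i\chi}\phi .
\end{equation}
In \emph{Lorenz gauge}, $\partial^\mu A_\mu=0$, it is a system of semilinear wave equations. In \emph{Coulomb gauge}, $\nabla\cdot\mathbf A=0$, the potential is one derivative smoother than $F$, but the equations are nonlocal.

In three space dimensions the energy is subcritical. Klainerman and Machedon \cite{KM} proved finite-energy global well-posedness in Coulomb gauge. Selberg and Tesfahun \cite{ST}, following \cite{DFS}, showed that the Lorenz condition also makes $A^\mu\partial_\mu\phi$ a null form. They obtained the same result in Lorenz gauge, although the potential seems to lose regularity there. In both gauges uniqueness is \emph{unconditional}, meaning that it holds without reference to the spaces used to construct the solution; see Zhou \cite{Zhou}, Masmoudi and Nakanishi \cite{MN}, and \cite{ST}. These proofs improve the space-time regularity of a given solution step by step, and the improvement comes from subcriticality.

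In four space dimensions, almost optimal local well-posedness is due to Selberg \cite{Selberg}. Krieger, Sterbenz and Tataru \cite{KST}, building on \cite{MS,RT}, proved global well-posedness for small energy. Arbitrary energy was treated by Oh and Tataru \cite{OT1,OT2,OT3} and by Krieger and L\"uhrmann \cite{KL}. In these works finite-energy solutions are unique as limits of smooth solutions. As far as we know, it has remained open whether the same data admit other solutions, even small ones that are continuous in the energy space.

We show that they do not. Every weak solution of \eqref{MKG} with locally bounded energy is, up to gauge, one of the solutions of \cite{OT3,KL}. For comparison with other critical problems, see \cite{Struwe,MP1} for uniqueness under energy inequalities, \cite{MP2} for wave maps in high dimensions, and \cite{CH} for the Yang-Mills heat flow in dimension four.

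We never estimate the weak solution in a space-time norm. Instead we smooth its data at time $s$, evolve them by the exact flow to a fixed time $T$, and show that the resulting electromagnetic field is almost independent of $s$. This is the nonlinear variation of constants formula of Alekseev \cite{Alekseev} and Gr\"obner. Its use for uniqueness is familiar from Bressan's theory of conservation laws \cite{Bressan}.

The error caused by smoothing tends to zero in $L^2\times\dot H^{-1}$, with no regularity to spare. By duality we therefore need to bound solutions of the linearized system exactly in $\dot H^1\times L^2$. To reduce to small energy we also need these solutions to be supported in a cone. We solve the linearized system in Lorenz gauge, the gauge used in \cite{ST}, which gives the support property. The resulting potential cannot be estimated at the energy level, but the Lorenz condition makes its bad part enter through a null form. We remove that null form exactly, and the correction does not affect gauge invariant quantities. The remaining terms are covered by the multilinear estimates of \cite{KST}, which we quote.

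The results are stated in section \ref{M}. Section \ref{N} exhibits the null structure of the linearized system, and section \ref{E} derives the estimate. Local uniqueness is proved in section \ref{L} for the electromagnetic field and in section \ref{LL} for the scalar field. In section \ref{G} a Baire category argument removes all continuity assumptions.

Some notation: $B_r$ is the ball $\abs x<r$ in $\R^4$, $\PP$ is the projection onto divergence-free vector fields, $L^pL^q=L^p_tL^q_x$, and $v[t]=(v(t),\partial_tv(t))$. We write $a\lesssim b$ for $a\le Cb$. The embeddings
\begin{equation}\label{Sob}
  \dot H^1\hookrightarrow L^4,\qquad L^4\cdot L^2\subset L^{4/3}\hookrightarrow\dot H^{-1}
\end{equation}
are used throughout.

\section{The main result}\label{M}

\begin{definition}
Let $I$ be an interval. A \emph{weak solution} on $I$ is a pair $(A,\phi)$ with
$$
  A\in L^2_\loc(I\times\R^4),\qquad
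  \phi\in L^\infty_\loc(I;L^4),\qquad
  F,D\phi\in L^\infty_\loc(I;L^2),
$$
which satisfies \eqref{MKG} in the sense of distributions in the interior of $I\times\R^4$.
\end{definition}

By the diamagnetic inequality, the condition on $\phi$ only says that $\phi$ vanishes at spatial infinity.

The state at time $t$ is $u(t)=(\ba,\be,f,g)=(\mathbf A,(F_{0j})_j,\phi,D_0\phi)(t)$. We set
$$
  \HH^1=\dot H^1\times L^2\times\dot H^1\times L^2,\qquad
  \HH^0=L^2\times\dot H^{-1}\times L^2\times\dot H^{-1},
$$
and let $\HH^\infty$ consist of those $u$ for which $\nabla^ku\in\HH^1$ for all $k\ge0$. In these variables \eqref{MKG} reads
\begin{gather}
  \label{Gauss}
  G(u)\equiv\nabla\cdot\be-\im(\bar fg)=0,\\
  \label{evol}
  \partial_tu=X(u)+\Gamma(u)A_0,
\end{gather}
where
$$
  X(u)=\Bigl(\be,\ \bigl(\partial^kF_{kj}-\im(f\overline{D_jf})\bigr)_j,\ g,\ D^kD_kf\Bigr),
  \qquad
  \Gamma(u)\chi=(\nabla\chi,0,i\chi f,i\chi g).
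$$
By \eqref{Sob},
\begin{equation}\label{cont}
  (u,\chi)\mapsto X(u)+\Gamma(u)\chi
  \quad\text{is a continuous polynomial map }\HH^1\times\dot H^1\to\HH^0 .
\end{equation}
The set of finite-energy Coulomb data is
$$
  \XX=\{u\in\HH^1:\ \nabla\cdot\ba=0,\ G(u)=0\}.
$$
It is sequentially weakly closed, by Rellich's theorem.

A \emph{Coulomb solution} on $I$ is a weakly continuous map $u\colon I\to\XX$ satisfying \eqref{evol} with $A_0=-\Delta^{-1}\nabla\cdot\be$. Such a map is locally bounded in $\HH^1$. From $\partial_t\ba=\PP\be$ and $\partial_tA_0=\Delta^{-1}\nabla\cdot\mathbf J$ we see that $\partial A,\partial\phi\in L^\infty_\loc(I;L^2)$.

\begin{lemma}\label{Coul}
Every weak solution is carried into a Coulomb solution by a transformation \eqref{gauge} with $\chi\in H^1_\loc(I\times\R^4)$.
\end{lemma}

\begin{proof}
Such transformations preserve weak solutions. Indeed, $D\phi$ becomes $e^{i\chi}D\phi$. The product rule applies to $\partial^\mu(e^{i\chi}D_\mu\phi)$, as one sees by mollifying $e^{i\chi}$, because $D\phi\in L^2_\loc$ has divergence $iA^\mu D_\mu\phi\in L^1_\loc$.

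Put $A^C_\mu=\Delta^{-1}\partial^kF_{k\mu}\in L^\infty_\loc(I;\dot H^1)$. By the Bianchi identity $A^C$ has curvature $F$, so $A^C=A+\partial\chi$ with $\chi\in H^1_\loc$. In the new gauge $u\in L^\infty_\loc(I;\HH^1)$ by \eqref{Sob}, and $\partial_tu\in L^\infty_\loc(I;\HH^0)$ by \eqref{cont}. Hence $u$ has a weakly continuous representative, with values in $\XX$.
\end{proof}

We use the large data theory in the following form.

\begin{theorem}[Oh and Tataru \cite{OT1,OT3}; see also \cite{KL}]\label{OT}
There is a continuous flow $\Phi\colon\R\times\XX\to\XX$, for the strong topology of $\HH^1$, whose orbits $t\mapsto\Phi_tu_0$ are Coulomb solutions. It conserves the energy and preserves $\XX\cap\HH^\infty$.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{Main}
Let $u$ be a Coulomb solution on an interval $I$, and let $t_0\in I$. Then
$$
  u(t)=\Phi_{t-t_0}u(t_0)\qquad\text{for all $t\in I$.}
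$$
Consequently every weak solution of \eqref{MKG} is gauge equivalent to an orbit of $\Phi$. In particular, it conserves the energy and extends to all times.
\end{theorem}

We obtain from it the counterpart in the critical dimension of the theorem of \cite{ST}, with the same choice of initial gauge. If a weak solution has $A\in C(\R;L^2_\loc)$, then \eqref{evol} shows that $u(t)$ is continuous with values in distributions, so $u(0)$ is well defined.

\begin{corollary}\label{Lor}
For each $u_0\in\XX$ there is exactly one weak solution on $\R$ with
$$
  A\in C(\R;L^2_\loc),\qquad \partial^\mu A_\mu=0,\qquad A_0(0)=0,\qquad u(0)=u_0 .
$$
\end{corollary}

\begin{corollary}\label{Weak}
If $u^n_0\in\XX$ converge weakly in $\HH^1$ to $u_0$, then $\Phi_tu_0^n$ converges weakly to $\Phi_tu_0$ for every $t$.
\end{corollary}

Apart from standard facts about smooth solutions of wave equations, the proof relies on two quoted results, Theorem \ref{OT} and Theorem \ref{KST} below. We do not treat positive mass, for which see the small data theory in \cite{Gavrus}. Nor do we treat the Yang-Mills equations, for which we have no analogue of Proposition \ref{Dual}.

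\section{Null structure of the linearized system in Lorenz gauge}\label{N}

In this section $(A,\phi)$ is a smooth solution of \eqref{MKG}, in any gauge, on $[0,\sigma]\times\R^4$, where $0<\sigma\le\frac12$.

\subsection{Jacobi fields}
A \emph{Jacobi field} is a smooth solution $(V,\psi)$ of the linearization of \eqref{MKG}:
\begin{align}
  \label{lin1}
  \square V_\mu-\partial_\mu\partial^\nu V_\nu&=K_\mu(V,\psi)
  \equiv\im\bigl(\psi\overline{D_\mu\phi}+\phi\overline{D_\mu\psi}\bigr)+\abs\phi^2V_\mu,\\
  \label{lin2}
  \square_A\psi&=2iV^\mu D_\mu\phi+i(\partial^\mu V_\mu)\phi .
\end{align}
The identity $\partial^\mu J_\mu=\im(\phi\overline{\square_A\phi})$ holds for all smooth pairs $(A,\phi)$. Linearizing it, we see that \eqref{lin2} alone implies $\partial^\mu K_\mu=0$. A direct computation gives
\begin{equation}\label{Kinv}
  K(\partial\chi,i\chi\phi)=0\qquad\text{for every real $\chi$.}
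\end{equation}

The state of a Jacobi field is the linearization of $u$,
$$
  w=(w_\ba,w_\be,w_f,w_g)=(\mathbf V,\ \partial_t\mathbf V-\nabla V_0,\ \psi,\ D_0\psi-iV_0\phi).
$$
It satisfies $dG(u)w=0$, which is the case $\mu=0$ of \eqref{lin1}. The state of $(\partial\chi,i\chi\phi)$ is $\Gamma(u)\chi$. We pair states by the symplectic form
$$
  \omega(w,r)=\int_{\R^4}\Bigl(w_\be\cdot r_\ba-w_\ba\cdot r_\be
  +\re\bigl(w_g\overline{r_f}-w_f\overline{r_g}\bigr)\Bigr)dx .
$$
An integration by parts gives
\begin{equation}\label{moment}
  \omega(\Gamma(u)\chi,r)=\int\chi\,dG(u)r\,dx .
\end{equation}

\begin{lemma}\label{Symp}
Let $w$ be the state of a Jacobi field with compact support in $x$. Let $r$ be the state of a Jacobi field defined near that support. Then $\omega(w(t),r(t))$ is constant.
\end{lemma}

\begin{proof}
For fixed $A_0$, the right side of \eqref{evol} is the Hamiltonian vector field of $\mathcal E(u)-\int A_0G(u)\,dx$. Its linearization in $u$ is therefore skew with respect to $\omega$. The equation for $w$ has one more term, $\Gamma(u)V_0$. It pairs to zero with $r$ by \eqref{moment}. The same applies to the extra term in the equation for $r$.
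\end{proof}

\subsection{The dual field}\label{dualfield}
Fix real vector fields $\mathbf b,\mathbf c\in C_c^\infty(B_1)$ with $\nabla\cdot\mathbf c=0$, and define the gauge invariant observable
$$
  \ell(u)=\int(\mathbf c\cdot\ba-\mathbf b\cdot\be)\,dx=\omega\bigl((\mathbf b,\mathbf c,0,0),u\bigr).
$$
As $\mathbf b$ and $\mathbf c$ vary, these observables test all components of $F$ on $B_1$. For the magnetic components, take $c_j=\partial^k\Omega_{kj}$ with $\Omega$ antisymmetric.

Let $(V,\psi)$ solve the linear wave system formed by $\square V=K(V,\psi)$ and \eqref{lin2}, with terminal data
\begin{equation}\label{terminal}
  V(\sigma)=(0,\mathbf b),\qquad
  \partial_tV(\sigma)=(\nabla\cdot\mathbf b,\mathbf c),\qquad
  \psi[\sigma]=0 .
\end{equation}
Then $\square\,\partial^\mu V_\mu=\partial^\mu K_\mu=0$. At $t=\sigma$ we have $\partial^\mu V_\mu=0$ and
$$
  \partial_t\partial^\mu V_\mu=K_0-\Delta V_0+\nabla\cdot\mathbf c=0 .
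$$
Hence $(V,\psi)$ is a Jacobi field in Lorenz gauge. We call it the \emph{dual field}. It satisfies $w(\sigma)=(\mathbf b,\mathbf c,0,0)$, and by finite speed of propagation it is supported in
\begin{equation}\label{supp}
  \abs x<1+\sigma-t\le\tfrac32 .
\end{equation}

\subsection{Null structure of the term $V^\mu D_\mu\phi$}
Write $V=V^{(0)}+W$, where $V^{(0)}$ is the free wave with the data \eqref{terminal}. It is smooth, satisfies the Lorenz condition and \eqref{supp}, and does not depend on $(A,\phi)$. Thus
$$
  \square W=K,\qquad \partial_tW_0=\nabla\cdot\mathbf W,\qquad W[\sigma]=0 .
$$
As in \cite{ST}, we group the curl-free part of $\mathbf W$ with $W_0$ and express it through the Lorenz condition. It equals $\nabla\chi$, where
$$
  \chi=\Delta^{-1}\nabla\cdot\mathbf W=\Delta^{-1}\partial_tW_0 .
$$
Then $W_0-\partial_t\chi=\Delta^{-1}\square W_0=\Delta^{-1}K_0$, and therefore
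\begin{equation}\label{null}
  W^\mu D_\mu\phi=\partial^\mu\chi\,D_\mu\phi+V'^\mu D_\mu\phi,
  \qquad
  V'\equiv W-\partial\chi=(\Delta^{-1}K_0,\PP\mathbf W).
\end{equation}
The first term is a covariant version of the null form $Q_0$. Since $\square_A\phi=0$,
$$
  2\partial^\mu\chi\,D_\mu\phi=\square_A(\chi\phi)-(\square\chi)\phi,
  \qquad \square\chi=-\partial^\mu V'_\mu .
$$
So this term can be absorbed into the unknown. Setting $\psi'=\psi-i\chi\phi$, we obtain
\begin{equation}\label{reduced}
\left\{
\begin{aligned}
  &\square_A\psi'=2iV'^\mu D_\mu\phi+i(\partial^\mu V'_\mu)\phi+2iV^{(0)\mu}D_\mu\phi,
  &&\psi'[\sigma]=0,\\
  &\Delta V'_0=K_0,\qquad\square\mathbf V'=\PP\mathbf K,
  &&\mathbf V'[\sigma]=0 .
\end{aligned}
\right.
\end{equation}
By \eqref{Kinv}, $\chi$ also disappears from the current:
\begin{equation}\label{K}
  K=\im\bigl(\psi'\overline{\partial\phi}+\phi\overline{\partial\psi'}\bigr)
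  +2\re(\psi'\bar\phi)A+\abs\phi^2V'+\abs\phi^2V^{(0)} .
\end{equation}
We shall never need to estimate $\chi$ inside the cone \eqref{supp}.

\section{The estimate for the dual field}\label{E}

We use the spaces $S^1$, $Y^1$ and $N\cap L^2\dot H^{-1/2}$ of Krieger, Sterbenz and Tataru \cite{KST}, restricted to a compact time interval as in \cite{OT2}. We denote them by $S$, $Y$ and $N$. Here
$$
  \norm v_Y=\norm{\partial v}_{L^\infty L^2}+\norm{\partial v}_{L^2\dot H^{1/2}},
$$
and for a potential we put $\norm A_{\mathcal A}=\norm{A_0}_Y+\norm{\mathbf A}_S$. Only the following properties are needed.

\begin{theorem}[\cite{KST}; see \cite{OT2} for time intervals]\label{KST}
The following hold on any compact interval containing the time $\sigma$, with absolute constants.

\textup{(i)} We have
\begin{gather*}
  \norm{\partial v}_{L^\infty L^2}+\norm v_{L^2L^8}\lesssim\norm v_S
  \lesssim\norm{v[\sigma]}_{\dot H^1\times L^2}+\norm{\square v}_N,\\
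  \norm q_N\lesssim\norm q_{L^1L^2}+\norm q_{L^2L^{8/5}} .
\end{gather*}

\textup{(ii)} If $u_0\in\XX\cap\HH^\infty$ has sufficiently small $\HH^1$ norm, the smooth Coulomb solution $(A,\phi)$ with these data satisfies
$\norm A_{\mathcal A}+\norm\phi_S\lesssim\norm{u_0}_{\HH^1}$. For this $A$ and all $\psi\in S$,
\begin{equation}\label{covlin}
  \norm\psi_S\lesssim\norm{\psi[\sigma]}_{\dot H^1\times L^2}+\norm{\square_A\psi}_N .
\end{equation}

\textup{(iii)} Let $K$ be a current with $\partial^\mu K_\mu=0$, given by a finite sum
$$
  K=\im\bigl(\phi_1\overline{\partial\phi_2}+\phi_2\overline{\partial\phi_1}\bigr)
  +\sum_l\re\bigl(\phi_1^l\overline{\phi_2^l}\bigr)C^l,
$$
and put $\Lambda=\norm{\phi_1}_S\norm{\phi_2}_S+\sum_l\Vert\phi^l_1\Vert_S\Vert\phi^l_2\Vert_S\Vert C^l\Vert_{\mathcal A}$. Define $U$ by $U_0=\Delta^{-1}K_0$, $\square\mathbf U=\PP\mathbf K$ and $\mathbf U[\sigma]=0$. Then, for all $\phi_3\in S$,
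\begin{gather}
  \label{bil}
  \norm U_{\mathcal A}\lesssim\Lambda,\\
  \label{tril}
  \norm{2U^\mu\partial_\mu\phi_3+(\partial^\mu U_\mu)\phi_3}_N\lesssim\Lambda\norm{\phi_3}_S .
\end{gather}
\end{theorem}

\begin{remark}
Part (iii) collects the multilinear estimates on which the Picard iteration of \cite{KST} is based. The low-high part of \eqref{tril} uses the cancellation between $U_0$ and $\mathbf U$ found by Machedon and Sterbenz \cite{MS}. In \cite{KST}, $\partial_tU_0$ is estimated through the expression $\Delta^{-1}\nabla\cdot\mathbf K$. We state the result only for conserved currents, where the two agree.

The one interaction that is not perturbative in \cite{KST} is that with the free part of the potential. For the background it is included in \eqref{covlin}. For the dual field the free part is the smooth function $V^{(0)}$, and this is why no regularity is lost below.
\end{remark}

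Both $S$ and $Y$ embed in $L^2L^8\cap L^\infty L^4$. So (i) and H\"older's inequality give
\begin{equation}\label{cubic}
  \norm{U^\mu A_\mu\phi}_N\lesssim\norm U_{\mathcal A}\norm A_{\mathcal A}\norm\phi_S .
\end{equation}

\begin{proposition}\label{Dual}
There is an absolute $\varepsilon_0>0$ with the following property. Let $\tilde u\in\XX\cap\HH^\infty$ satisfy $\norm{\tilde u}_{\HH^1}\le\varepsilon_0$, with $\tilde f,\tilde g$ compactly supported. Let $w$ be the state at $t=0$ of the dual field along $\Phi_t\tilde u$, and put $\chi_*=\Delta^{-1}\nabla\cdot w_\ba$. Then
\begin{gather}
  \label{dual1}
  \norm{w-\Gamma(\tilde u)\chi_*}_{\HH^1}\le C,\\
  \label{dual2}
  \abs{\chi_*(x)}+\abs x\abs{\nabla\chi_*(x)}\le C\abs x^{-1}\qquad\text{for $\abs x\ge2$},
\end{gather}
where $C$ depends only on $\mathbf b$ and $\mathbf c$.
\end{proposition}

\begin{proof}
The functions $\phi$, $\psi'$ and $K$ are smooth and compactly supported in $x$. By Theorem \ref{KST}(i) and $\partial_tV_0'=\Delta^{-1}\nabla\cdot\mathbf K$, the norms $\norm{\psi'}_S$ and $\norm{V'}_{\mathcal A}$ on $[0,\sigma]$ are finite. Choose $M=M(\mathbf b,\mathbf c)$ so that $\Vert V^{(0)}\Vert_{\mathcal A}+\Vert V^{(0)}\Vert_{L^\infty}\le M$.

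Apply Theorem \ref{KST}(iii) to the current \eqref{K}. By \eqref{reduced} we have $U=V'$, so
$$
  \norm{V'}_{\mathcal A}\lesssim\Lambda\lesssim
  \varepsilon_0\norm{\psi'}_S+\varepsilon_0^2\bigl(\norm{V'}_{\mathcal A}+M\bigr).
$$
Since $V^{(0)}$ is supported in $B_{3/2}$, part (i) gives
$$
  \Vert V^{(0)\mu}D_\mu\phi\Vert_N\lesssim M\norm{D\phi}_{L^\infty L^2}\lesssim\varepsilon_0M .
$$
Applying \eqref{covlin}, \eqref{tril} and \eqref{cubic} to the first equation in \eqref{reduced}, we get
$$
  \norm{\psi'}_S\lesssim\varepsilon_0\Lambda+\varepsilon_0^2\norm{V'}_{\mathcal A}+\varepsilon_0M .
$$
The implicit constants are absolute. For small $\varepsilon_0$ we conclude that $\norm{\psi'}_S+\norm{V'}_{\mathcal A}\lesssim M$.

The state of $(V^{(0)}+V',\psi')$ at $t=0$ is $w-\Gamma(\tilde u)\chi(0)$, which is therefore bounded in $\HH^1$. The function $\chi_*-\chi(0)=\Delta^{-1}\nabla\cdot\mathbf V^{(0)}(0)$ is bounded in every $H^k$ in terms of $\mathbf b$ and $\mathbf c$. This proves \eqref{dual1}.

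For $\abs x>\frac32$ we have $w=0$ by \eqref{supp}. In that region $\nabla\chi_*$ is harmonic, and it is bounded in $L^4$ by the first component of \eqref{dual1}. By the mean value property it is bounded on $\abs x=2$. It vanishes at infinity, so comparison with the harmonic function $\abs x^{-2}$ gives $\abs{\nabla\chi_*}\le C\abs x^{-2}$ for $\abs x\ge2$. Integrating radially from infinity, where $\chi_*$ vanishes, we obtain \eqref{dual2}.
\end{proof}

\section{Local uniqueness, part I}\label{L}

This section and the next prove the following.

\begin{theorem}\label{Local}
Let $u$ and $u^\sharp$ be Coulomb solutions on $[0,\tau_0]$ with $u(0)=u^\sharp(0)=u_0$. Assume that both are strongly continuous in $\HH^1$ at the single time $t=0$. Then $u=u^\sharp$ on $[0,\tau]$ for some $\tau>0$.
\end{theorem}

Here we show that the two potentials agree.

\subsection{Localization of the data}
We measure the local size of a state by
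$$
  \nu(u)=\norm{(\nabla\ba,\be,\nabla f,g)}_{L^2(B_4)}+\norm{(\ba,f)}_{L^4(B_4)} .
$$
The next lemma is a simple form of the excision and gluing technique of \cite{OT1}.

\begin{lemma}\label{Glue}
Let $u\in\XX\cap\HH^\infty$ with $\nu(u)\le1$. There is $\tilde u\in\XX\cap\HH^\infty$ such that $\tilde u=u$ on $B_2$, $\tilde f$ and $\tilde g$ are compactly supported, and $\norm{\tilde u}_{\HH^1}\lesssim\nu(u)$.
\end{lemma}

\begin{proof}
Let $p$ be smooth and supported in $3\le\abs x\le4$. Then $\mathbf v=\nabla\Delta^{-1}p$ is harmonic and divergence free in $B_3$. There we have $v_j=\partial^k\Omega_{jk}$, with
$$
  \Omega_{jk}(x)=\int_0^1\theta^2\bigl(x_kv_j(\theta x)-x_jv_k(\theta x)\bigr)\,d\theta .
$$
Take $\zeta_1\in C_c^\infty(B_{5/2})$ equal to $1$ on $B_2$, and set $(\mathcal Rp)_j=v_j-\partial^k(\zeta_1\Omega_{jk})$. Then $\nabla\cdot\mathcal Rp=p$, and $\mathcal Rp=0$ on $B_2$. By \eqref{Sob} and interior estimates for harmonic functions,
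$$
  \norm{\mathcal Rp}_{L^2}\lesssim\norm p_{L^{4/3}},\qquad
  \norm{\mathcal Rp}_{\dot H^1}\lesssim\norm p_{L^2} .
$$
Now take $\zeta\in C_c^\infty(B_4)$ equal to $1$ on $B_3$, and define $\tilde f=\zeta f$, $\tilde g=\zeta g$ and
$$
  \tilde\ba=\zeta\ba-\mathcal R(\nabla\zeta\cdot\ba),\qquad
  \tilde\be=\zeta\be+\mathcal R\bigl((\zeta^2-\zeta)\im(\bar fg)-\nabla\zeta\cdot\be\bigr).
$$
Both constraints hold, and the bound follows from H\"older's inequality.
\end{proof}

Fix $\varepsilon_1\in(0,1]$ such that $\nu(u)\le\varepsilon_1$ implies $\norm{\tilde u}_{\HH^1}\le\varepsilon_0$.

\subsection{The observable as a function of the data}
For data $u\in H^{10}(B_2)$, not necessarily satisfying any constraint, consider the semilinear wave system
\begin{equation}\label{LorSys}
  \square A=J,\quad\square_A\phi=0,\qquad
  A[0]=\bigl((0,\ba),(\nabla\cdot\ba,\be)\bigr),\quad\phi[0]=(f,g),
\end{equation}
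in the cone $\abs x\le2-t$, $0\le t\le\sigma\le\frac12$. When a classical solution exists there, let $\OO(\sigma,u)$ be the value of $\ell$ on its state at time $\sigma$. By the standard theory of semilinear wave equations, the domain of $\OO$ is relatively open in $[0,\frac12]\times H^{10}(B_2)$, and $\OO$ is of class $C^1$. Clearly $\OO(0,u)=\ell(u)$.

For solutions of \eqref{LorSys}, $\partial^\mu A_\mu$ is the free wave with data $(0,G(u))$. Thus \eqref{LorSys} is M-K-G in Lorenz gauge when $G(u)=0$. In that case the derivative of the solution in a direction $r$ with $dG(u)r=0$ is a Jacobi field, whose initial state is $r$.

For a state $r$ we write $r^*=(r_\ba,\PP r_\be,r_f,r_g)$.

\begin{lemma}\label{Deriv}
Let $u\in\XX\cap\HH^\infty$ with $\nu(u)\le\varepsilon_1$, and let $0<\sigma\le\frac12$. Then $\OO(\sigma,u)$ is defined and equals $\ell(\Phi_\sigma\tilde u)$. Moreover, let $\dot u$ have components in $H^\infty$ and satisfy $dG(u)\dot u=0$, and let $\alpha\in\dot H^1$ be real with $\nabla\alpha\in H^\infty$. Then
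$$
  \bigl|d_u\OO(\sigma,u)\dot u-\partial_\sigma\OO(\sigma,u)\bigr|
  \le C\bigl(1+\norm u_{\HH^1}\bigr)\norm{r^*}_{\HH^0},
  \qquad r=\dot u-X(u)-\Gamma(u)\alpha,
$$
where $C$ depends only on $\mathbf b$ and $\mathbf c$.
\end{lemma}

\begin{proof}
Let $(A,\phi)$ be the smooth Coulomb solution with data $\tilde u$. Solve
\begin{equation}\label{toLor}
  \square\vartheta=\partial_tA_0,\qquad\vartheta[0]=(0,-A_0(0)).
\end{equation}
The pair $(A+\partial\vartheta,e^{i\vartheta}\phi)$ solves \eqref{LorSys} with data $\tilde u$, which equal $u$ on $B_2$. Since $\ell$ is gauge invariant, the first claim follows.

The dual field along this Lorenz solution is $(V,e^{i\vartheta}\psi)$. As $\vartheta(0)=0$, its initial state is the $w$ of Proposition \ref{Dual}. By \eqref{supp} its support stays inside the cone $\abs x<2-t$. We apply Lemma \ref{Symp} to two Jacobi fields: the derivative of the Lorenz solution in the direction $\dot u$, and its derivative in $t$. The latter has initial state $X(u)$ on $B_2$, because the temporal potential vanishes initially. We obtain
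$$
  d_u\OO(\sigma,u)\dot u=\omega(w,\dot u),\qquad
  \partial_\sigma\OO(\sigma,u)=\omega(w,X(u)).
$$
Also $\omega(w,\Gamma(u)\alpha)=0$ by \eqref{moment}. So the quantity to be estimated is $\omega(w,r)$.

Both $X(u)$ and $\Gamma(u)\alpha$ are annihilated by $dG(u)$, so $dG(u)r=0$. The components of $r$, as well as $\chi_*$, belong to $H^\infty$. Hence \eqref{moment} gives
$$
  \omega(w,r)=\omega(z,r),\qquad z=w-\Gamma(u)\chi_* .
$$
The difference between $z$ and $w-\Gamma(\tilde u)\chi_*$ is $(0,0,i\chi_*(\tilde f-f),i\chi_*(\tilde g-g))$, which vanishes on $B_2$. By \eqref{dual1} and \eqref{dual2}, $\norm z_{\HH^1}\le C(1+\norm u_{\HH^1})$. Finally, $z_\ba=\PP w_\ba$ is divergence free, so
$$
  \abs{\omega(z,r)}=\abs{\omega(z,r^*)}\lesssim\norm z_{\HH^1}\norm{r^*}_{\HH^0}. \qedhere
$$
\end{proof}

\subsection{Smoothing the weak solution}
Let $\rho_h$ be a standard mollifier on $\R^4$. For $u\in\XX$ put $f^h=\rho_h*f$, $g^h=\rho_h*g$ and
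$$
  u^h=\Bigl(\rho_h*\ba,\ \ \rho_h*\PP\be+\nabla\Delta^{-1}\im\bigl(\overline{f^h}g^h\bigr),\ \ f^h,\ \ g^h\Bigr).
$$
Then $u^h\in\XX\cap\HH^\infty$. By \eqref{Sob}, $u^h\to u$ in $\HH^1$ as $h\to0$, and the maps $u\mapsto u^h$ are Lipschitz on bounded subsets of $\XX$, uniformly in $h$.

Now let $u$ and $u^\sharp$ be as in Theorem \ref{Local}. After rescaling we may assume that $\nu\le\varepsilon_1/2$ for every translate of $u_0$. By strong continuity at $t=0$ and the properties just listed, $\norm{u^h(s)-u_0}_{\HH^1}$ is as small as we wish when $s$ and $h$ are small. So there is $\tau\in(0,\frac12]$ such that, for all small $h$,
\begin{equation}\label{small}
  \nu(u^h(s))\le\varepsilon_1\qquad\text{for $0\le s\le\tau$.}
\end{equation}
We choose $\tau$ so that this holds for all spatial translates of both $u$ and $u^\sharp$.

\begin{lemma}\label{Field}
For $0\le T\le\tau$ and all $\mathbf b,\mathbf c$ as in section \ref{dualfield},
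$$
  \ell(u(T))=\lim_{h\to0}\OO(T,u_0^h).
$$
\end{lemma}

\begin{proof}
We have $\partial_su\in L^\infty\HH^0$. For fixed $h$ it follows that the components of $\partial_su^h$ are bounded in every $H^k$. Differentiating $G(u^h)=0$ gives $dG(u^h)\partial_su^h=0$. By \eqref{small}, the function $s\mapsto\OO(T-s,u^h(s))$ is defined and Lipschitz on $[0,T]$. We estimate its derivative by Lemma \ref{Deriv}, with $\alpha=\rho_h*A_0(s)$, and obtain
$$
  \bigl|\ell(u^h(T))-\OO(T,u^h_0)\bigr|\le C\int_0^T\norm{r_h^*(s)}_{\HH^0}ds .
$$
Here $C$ is independent of $h$, and by \eqref{evol}
$$
  r_h^*=\rho_h*\bigl(X(u)+\Gamma(u)A_0\bigr)^*-\bigl(X(u^h)+\Gamma(u^h)(\rho_h*A_0)\bigr)^* .
$$
Note that $\PP$ has removed the time derivative of the gradient term in the definition of $u^h$.

For each $s$ we have $u^h(s)\to u(s)$ in $\HH^1$ and $\rho_h*A_0(s)\to A_0(s)$ in $\dot H^1$. By \eqref{cont}, $r_h^*(s)\to0$ in $\HH^0$, with a bound uniform in $s$ and $h$. Dominated convergence completes the proof.
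\end{proof}

The limit in Lemma \ref{Field} depends only on $u_0$. Hence $F=F^\sharp$ on $[0,\tau]\times B_1$, and by translation on $[0,\tau]\times\R^4$. A Coulomb potential is determined by its curvature, so
\begin{equation}\label{sameA}
  A=A^\sharp\qquad\text{on $[0,\tau]\times\R^4$.}
\end{equation}

\section{Local uniqueness, part II}\label{LL}

It remains to show that $\delta=\phi-\phi^\sharp$ vanishes. Let $Q=(0,\tau)\times B_1$. For a potential $U\in L^\infty L^4$ define
$$
  \mathcal B_U(v_1,v_2)=\int_Q(\partial^\mu-iU^\mu)v_1\,\overline{(\partial_\mu-iU_\mu)v_2}\,dx\,dt .
$$
This form is bounded on $H^1(Q)$, since $H^1(Q)\subset L^2L^4$. By \eqref{sameA} we have $\square_A\delta=0$, and both $\delta$ and $D_0\delta$ vanish at $t=0$. By density,
\begin{equation}\label{weakdelta}
  \mathcal B_A(v,\delta)=0
\end{equation}
for all $v\in H^1(Q)$ vanishing near the top and the lateral boundary of $Q$. We construct enough test functions $v$ from the smooth solutions of the previous section.

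Let $A^h$ be the potential of the smooth Coulomb solution whose data are obtained from $u_0^h$ by Lemma \ref{Glue}. By Theorem \ref{KST}(ii), $A^h$ is bounded in $H^1(Q)\cap L^\infty L^4$. Along a sequence $h\to0$ it converges to some $A^\infty$ in this class, weakly in $H^1(Q)$ and strongly in $L^2(Q)$. By Lemmas \ref{Deriv} and \ref{Field}, the curvature of $A^h$ converges to $F$ in the sense of distributions on $Q$. Since $Q$ is convex,
$$
  A^\infty=A+\partial\eta\quad\text{on $Q$},\qquad\text{with $\eta$ real and $\partial\eta\in L^\infty L^4$.}
$$
In particular, multiplication by $e^{\pm i\eta}$ preserves $H^1(Q)$.

Let $q\in C_c^\infty((0,\tau)\times B_{1/4})$, and solve $\square_{A^h}v^h=q$ with $v^h[\tau]=0$. The functions $v^h$ are smooth, are supported in $\abs x\le\frac34$, and vanish in a fixed neighbourhood of $t=\tau$. By \eqref{covlin} they are bounded in $H^1(Q)$. Pass to a subsequence converging to some $v$, weakly in $H^1(Q)$ and strongly in $L^2(Q)$. Then $(\partial-iA^h)v^h$ converges weakly in $L^2(Q)$ to $(\partial-iA^\infty)v$. Therefore
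$$
  \int_Qq\,\bar\varphi\,dx\,dt=-\mathcal B_{A^\infty}(v,\varphi)
$$
for smooth $\varphi$ vanishing at $t=0$. By density this holds for all $\varphi\in H^1(Q)$ with zero trace at $t=0$. Taking $\varphi=e^{i\eta}\delta$ and using \eqref{weakdelta}, we find
$$
  \int_Qq\,\overline{e^{i\eta}\delta}\,dx\,dt
  =-\mathcal B_{A^\infty}(v,e^{i\eta}\delta)
  =-\mathcal B_A(e^{-i\eta}v,\delta)=0 .
$$
The function $\eta$ does not depend on $q$, so $\delta=0$ on $(0,\tau)\times B_{1/4}$. By translation, $\delta=0$ on $(0,\tau)\times\R^4$. Together with \eqref{sameA} and weak continuity, this gives $u=u^\sharp$ on $[0,\tau]$. Theorem \ref{Local} is proved.

\section{Global uniqueness}\label{G}

\subsection{Proof of Theorem \ref{Main}}
Let $u$ be a Coulomb solution on $I$. Call $t\in I$ \emph{regular} if $u$ agrees with an orbit of $\Phi$ on a neighbourhood of $t$ in $I$. Let $Z$ be the set of the remaining times; it is closed in $I$. We apply Theorem \ref{Local} in both time directions, with an orbit of $\Phi$ as the second solution. This shows that
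\begin{equation}\label{reg}
  \text{every time at which $u$ is strongly continuous is regular.}
\end{equation}

On each component of $I\setminus Z$, the group property implies that $u$ agrees with a single orbit. That orbit is defined and continuous for all times. By weak continuity of $u$, the agreement extends to those endpoints of the component that lie in $I$.

Suppose that $Z\ne\emptyset$. The function $t\mapsto\norm{u(t)}_{\HH^1}$ is lower semicontinuous, and $Z$ is locally compact. By Baire's theorem, the restriction of this function to $Z$ has a point of continuity $t_*\in Z$. Weak convergence together with convergence of the Hilbert norms implies strong convergence, so $u|_Z$ is strongly continuous at $t_*$.

Now let $t\to t_*$ through regular times. Let $z(t)\in Z$ be the endpoint of the component of $t$ that lies between $t$ and $t_*$, possibly equal to $t_*$. Then $z(t)\to t_*$, and by continuity of $\Phi$,
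$$
  u(t)=\Phi_{t-z(t)}u(z(t))\longrightarrow u(t_*)\qquad\text{in $\HH^1$.}
$$
So $u$ is strongly continuous at $t_*$, which contradicts \eqref{reg}. Hence $Z=\emptyset$, and $u$ is a single orbit. The statement about weak solutions follows from Lemma \ref{Coul}. \qed

\subsection{Proof of Corollary \ref{Lor}}
Let $(A^C,\phi^C)$ be the solution $\Phi_tu_0$. Then $A^C\in C(\R;\dot H^1)$ and $\partial_tA^C_0\in C(\R;L^2)$. Let $\vartheta$ solve \eqref{toLor} for this potential. By the energy inequality, $\partial\vartheta\in C(\R;\dot H^1+L^2)$. So $(A^C+\partial\vartheta,e^{i\vartheta}\phi^C)$ has the required properties.

Conversely, let $(A,\phi)$ be any solution as in the corollary. By Theorem \ref{Main} it equals $(A'+\partial\chi,e^{i\chi}\phi')$, where $(A',\phi')$ is an orbit of $\Phi$. Then $\partial\chi\in C(\R;L^2_\loc)$. The fields $\mathbf A(0)$ and $\mathbf A'(0)$ lie in $\dot H^1$, are divergence free and have the same curl, so they coincide. Thus $\chi(0)$ is a constant, which we absorb into $\phi'$. Now $(A',\phi')$ has data $u_0$, so it equals $(A^C,\phi^C)$. The Lorenz condition and $A_0(0)=0$ say that $\chi$ solves \eqref{toLor}. Hence $\chi=\vartheta$. \qed

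\subsection{Proof of Corollary \ref{Weak}}
On $\XX$ the energy controls the $\HH^1$ norm, by the diamagnetic inequality and \eqref{Sob}. So $u^n(t)=\Phi_tu_0^n$ is bounded in $\HH^1$, and by \eqref{cont} $\partial_tu^n$ is bounded in $\HH^0$. Every subsequence therefore has a further subsequence converging weakly, for each $t$, to a weakly continuous curve $u(t)\in\XX$.

For each $t$, the functions $\ba^n$, $f^n$ and $A_0^n$ converge strongly in $L^3_\loc$. This suffices to pass to the limit in \eqref{evol}. So $u$ is a Coulomb solution with $u(0)=u_0$, and Theorem \ref{Main} gives $u(t)=\Phi_tu_0$. The limit is the same for all subsequences, so the whole sequence converges. \qed

\end{document}
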